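\documentclass[11pt]{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\op}[1]{\operatorname{#1}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cond}[thm]{Condition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\title{Abelian Varieties of Prime Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This article determines, for every $g\ge2$, the asymptotic probability that a
principally polarized abelian variety of dimension $g$ over $\F_p$ has a prime
number of points. The case $g=2$ proves the conjectures of Castryck, Folsom,
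Hubrechts, and Sutherland on Jacobians of prime order. The proof rests on
estimates for orbital integrals that quantifier elimination makes uniform in
the prime.
\end{abstract}
\maketitle

\section{Introduction}

Galbraith and McKee have proposed an asymptotic formula for the probability
that an elliptic curve over $\F_p$ has a prime number of points \cite{GM}.
Castryck, Folsom, Hubrechts, and Sutherland carried the heuristic over to
genus two \cite{CFHS}. They conjecture that the Jacobian of a random curve of
genus two has prime order with probability asymptotic to $c_p/(2\log p)$, for
an explicit Euler product $c_p$. The best earlier results known to us are lower
bounds that fall short by powers of $\log p$. Such a bound underlies the
primality test of Adleman and Huang \cite{AH}; see also \cite{LPP}. This
article proves the conjecture, with an error smaller than every power of
$1/\log p$ (Corollary~\ref{cor:two}). It also proves the corresponding formula
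for principally polarized abelian varieties of each dimension $g\ge2$
(Theorem~\ref{thm:main}).

The number of varieties with a given Frobenius polynomial is a product of
$\ell$-adic orbital integrals, one for each prime $\ell$. To sum this product
against the primes, we replace it by a short sum of periodic functions, and
for that we need to control all the integrals at once. The idea for doing so is
taken from Hales \cite{Ha}. He observed that a definable set of integers that is
bounded in each local field is bounded independently of the field, and he
applied this to averaged orbital integrals. We use his argument to turn
convergence in each field into a uniform rate of convergence. We also use a
sharp uniform bound that Cluckers, Glazer, and Hendel obtained by related
methods \cite{CGH}.

The product formula is due to Gekeler for $g=1$ \cite{Ge}, and to Achter,
Altu\u{g}, Garcia, and Gordon in general \cite{AAGG}. David, Koukoulopoulos,
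and Smith averaged it to deduce the Galbraith--McKee conjecture from an
unproved hypothesis on primes in short intervals \cite{DKS}. In higher
dimension, the closest work is \cite{MY}, which counts varieties with a fixed
trace. Our treatment of the tail of the product follows the large sieve of Duke
and Kowalski \cite{DK}.

Throughout, $g\ge2$ is fixed and $p$ is a large prime. Constants may depend on
$g$ and on other fixed parameters, but never on $p$ or $\ell$. The letter $C$
denotes a constant that can change from line to line.

\section{Volume bounds}

Pas's language has sorts for a valued field, its residue field, and its value
group, with symbols for the valuation and the angular component \cite{P}. We
interpret it in the fields $\Q_\ell$. Two standard facts are needed.

The first concerns a formula whose free variables all belong to the value group.
\emph{As $\ell$ runs over the primes, such a formula defines only finitely many
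different subsets of $\Z^n$, and each of them is a Presburger set.} Indeed, for
large $\ell$, elimination of quantifiers gives an equivalent formula
$\bigvee_i(\psi_i\wedge L_i)$, where $\psi_i$ is a sentence about the residue
field and $L_i$ is a Presburger formula \cite[proof of Theorem~2]{Ha}. Each of
the remaining primes contributes one more Presburger set \cite{Cl}.

The second concerns a definable family of sets $X_y\subset\Z_\ell^n$. Write
$|m|=m_1+\cdots+m_n$. \emph{There are a definable family $M_y\subset\N^n$ and a
constant $C$ such that, for all $\ell$ and $y$,}
\begin{equation}\label{eqn:cell}
 \sum_{m\in M_y}\ell^{-|m|}\ \le\ \op{vol}(X_y)\ \le\
 \ell^{C}\sum_{m\in M_y}\ell^{-|m|}.
\end{equation}
This is what cell decomposition gives when it is applied to one variable after
another. Up to a null set, $X_y$ is partitioned into pieces on which the $i$th
coordinate, given the earlier ones, ranges over a ball of radius $\ell^{-m_i}$.
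The pieces with given $m$ are indexed by a bounded number of residue variables.
See \cite{P} for large $\ell$, and \cite{Den} for each remaining $\ell$.

Now let $X_{k,y}\subset\Z_\ell^n$ be a definable family with a distinguished
parameter $k\in\N$, and let $e\in\N$.

\begin{cond}\label{cond:decay}
For every prime $\ell$,
$$\lim_{k\to\infty}\ \sup_y\ \ell^{ek}\op{vol}(X_{k,y})=0.$$
\end{cond}

\begin{thm}\label{thm:decay}
If Condition~\ref{cond:decay} holds, then there are constants $C$ and
$\delta>0$ such that, for all $\ell$, $k$, and $y$,
$$\ell^{ek}\op{vol}(X_{k,y})\le\ell^{C-\delta k}.$$
\end{thm}

Thus the convergence is exponential, with an exponent that is the same for all
primes.

\begin{proof}
Choose $M_{k,y}$ as in (\ref{eqn:cell}), and put
$$T_\ell=\{(k,t)\in\Z^2\ :\ t=|m|-ek\text{ for some $y$ and some }
m\in M_{k,y}\}.$$
By the first fact, the $T_\ell$ are Presburger sets, and only finitely many
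different ones occur. When the fiber of $T_\ell$ over $k$ is nonempty, let
$t_\ell(k)\ge-ek$ be its least element. The lower bound in (\ref{eqn:cell}) and
Condition~\ref{cond:decay} show that $t_\ell(k)\to\infty$ as $k\to\infty$ in
the domain of $t_\ell$.

Outside a finite set, a Presburger function of one variable is linear on each
of finitely many arithmetic progressions. Here the slopes must be positive.
Hence $t_\ell(k)\ge2\delta k-C$ for some $\delta>0$ and $C$. Since there are only
finitely many functions $t_\ell$, one choice of $\delta$ and $C$ serves for all
$\ell$.

At most $(u+1)^n$ vectors $m\in\N^n$ have $|m|=u$. The upper bound in
(\ref{eqn:cell}) now gives
$\ell^{ek}\op{vol}(X_{k,y})\ll(k+1)^n\ell^{C-2\delta k}$. As
$(k+1)^n\ll2^{\delta k}$, the theorem follows on increasing $C$.
\end{proof}

\section{Some local densities}

Let $G=GSp_{2g}$ and $G_1=Sp_{2g}$, as group schemes over $\Z$. An element
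$\gamma\in G$ with multiplier $\mu$ has characteristic polynomial
$$x^{2g}+a_1x^{2g-1}+\cdots+a_gx^g+\mu a_{g-1}x^{g-1}+\cdots
+\mu^{g-1}a_1x+\mu^g .$$
This defines a morphism $\op{ch}=(a,\mu):G\to\mathbb{A}^g\times\mathbb{G}_m$.

Over $\bar\Q$, after extracting a square root of $\mu$, this morphism becomes
the product of the Steinberg map of $G_1$ with an identity map. It is therefore
flat, and its fibers are normal. Each fiber is a homogeneous bundle whose fiber
is the unipotent variety of a reductive group \cite{St1}. Consequently the
fibers of $\op{ch}$ have rational singularities \cite{He}.

We quote two results about a dominant morphism $\phi:X\to Y$ of schemes of
finite type over $\Z$. Assume that $X_\Q$ and $Y_\Q$ are smooth and
geometrically irreducible, and that $\phi_\Q$ is flat of relative dimension $e$,
with fibers that have rational singularities.
\begin{enumerate}
\item[(i)] For $y\in Y(\Z/\ell^k)$ with reduction $\bar y\in Y(\F_\ell)$, we have
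$$\ell^{-ke}\,\#\phi^{-1}(y)=\ell^{-e}\,\#\phi^{-1}(\bar y)+O(1/\ell),$$
uniformly in $\ell$, $k$, and $y$ \cite[Theorem~A]{CGH}.
\item[(ii)] For each $\ell$, the push-forward of a smooth compactly supported
measure on $X(\Q_\ell)$ has a continuous density. Its value at $y$ is the
integral of the Leray measure over the smooth part of the fiber at $y$
\cite[Theorems~3.4 and~3.16]{AA}.
\end{enumerate}

For $\ell\ne p$, $k\ge1$, and $a\in\Z^g$, define
$$\nu_{\ell,k}(a)=\ell^{kg}\,
\frac{\#\{\gamma\in G(\Z/\ell^k)\ :\ \op{ch}(\gamma)=(a,p)\}}{\#G_1(\Z/\ell^k)} .$$
Put $\nu_{\ell,0}=1$ and $\Delta_{\ell^k}=\nu_{\ell,k}-\nu_{\ell,k-1}$. Put
$\Delta_{p^k}=0$ for $k\ge1$, and extend the definition of $\Delta_d$ to all
$d\ge1$ by multiplicativity. The function $\Delta_d$ has period $d$.

Write $\E$ for the mean of a periodic function on $\Z^g$. The average of
$\nu_{\ell,k}$ over a residue class modulo $\ell^{k-1}$ is $\nu_{\ell,k-1}$.
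Hence $\Delta_{\ell^k}$ is orthogonal to all functions of period $\ell^{k-1}$,
and
\begin{equation}\label{eqn:orth}
\E(\Delta_d\Delta_{d'})=0\qquad(d\ne d').
\end{equation}

\begin{thm}\label{thm:local}
There is $\delta>0$ such that, uniformly in $\ell\ne p$, $k\ge1$, and $a$,
$$\nu_{\ell,k}(a)=1+O(1/\ell),\qquad
\Delta_{\ell^k}(a)\ll\ell^{-3/4-\delta k}.$$
In particular, $\nu_\ell(a)=\lim_k\nu_{\ell,k}(a)$ exists and is $1+O(1/\ell)$.
\end{thm}

\begin{proof}
We have
$\#G_1(\Z/\ell^k)=\ell^{k(2g^2+g)}\prod_{i\le g}(1-\ell^{-2i})$. By (i), it is
enough to prove the first estimate for $k=1$, and we may take $\ell$ odd. The
semisimple elements of $G(\bar\F_\ell)$ with $\op{ch}=(a,p)$ form one
$G_1$-orbit, with connected reductive stabilizers of rank $g$. By Lang's
theorem, its rational points form one orbit of $G_1(\F_\ell)$. Let $Z$ be the
stabilizer of one of them. The group $Z(\F_\ell)$ has $\ell^{\dim Z-g}$
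unipotent elements \cite{St2}. The Jordan decomposition then gives
$$\nu_{\ell,1}(a)=\ell^{\dim Z}/\#Z(\F_\ell)=1+O(1/\ell).$$

For the second estimate, differentiate $a_1,\ldots,a_g$ along a $\Z$-basis of
left invariant vector fields of $G_1$. For $\gamma\in G(\Z_\ell)$, let
$r(\gamma)$ be the least valuation of a $g\times g$ minor of the resulting
matrix. It is finite exactly when $\op{ch}$ is smooth at $\gamma$ over
$\Q_\ell$. Let $k\ge3$, and set $j=\lfloor(k-1)/2\rfloor$.

We claim that the elements with $r(\gamma)<j$ contribute nothing to
$\Delta_{\ell^k}$. They form a union of cosets of the $j$th congruence subgroup
of $G_1(\Z_\ell)$. In coordinates $u\in\ell^j\Z_\ell^{\dim G_1}$ on the coset of
$\gamma$, the map $a$ is an integral power series $a(\gamma)+Lu+\cdots$, and the
image of $L$ on integral vectors contains $\ell^{j-1}\Z_\ell^g$. By Hensel's
lemma, Haar measure on the coset pushes forward to the uniform measure on
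$a(\gamma)+L(\ell^j\Z_\ell^{\dim G_1})$. This measure is invariant under
translation by $\ell^{2j-1}\Z_\ell^g$, and so under translation by
$\ell^{k-1}\Z_\ell^g$. The claim follows.

For $y\in\Z_\ell^g\times\Z_\ell^\times$, let $X_{k,y}\subset M_{2g}(\Z_\ell)$
consist of the matrices whose reduction modulo $\ell^k$ lies in $G$, has
$\op{ch}\equiv y$, and has $r\ge j$. This is a definable family. The claim gives
$$|\Delta_{\ell^k}(a)|\ll\sup_y\ \ell^{2g^2k}\op{vol}(X_{k,y}).$$

Fix $\ell$. Restrict Haar measure on $G(\Z_\ell)$ to the compact open set
$\{r\ge j\}$, and let $\varphi_j$ be the density of its push-forward under
$\op{ch}$. By (ii), the functions $\varphi_j$ are continuous, and by dominated
convergence on each fiber they decrease pointwise to zero. By Dini's theorem
they tend to zero uniformly. Up to a factor bounded in $k$, the quantity
$\ell^{2g^2k}\op{vol}(X_{k,y})$ is the average of $\varphi_j$ over a ball. Thus
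Condition~\ref{cond:decay} holds.

Theorem~\ref{thm:decay} yields $|\Delta_{\ell^k}|\le\ell^{C-\delta'k}$ for some
$\delta'>0$, and an increase in $C$ covers $k\le2$. We also know that
$\Delta_{\ell^k}\ll\ell^{-1}$. Take the geometric mean of these two bounds, with
weight $1/(4C+4)$ on the first.
\end{proof}

Let $\op{rad}(d)$ be the product of the primes dividing $d$, and let $\omega(d)$
be their number. The theorem implies
\begin{equation}\label{eqn:delta}
|\Delta_d(a)|\le C^{\omega(d)}\op{rad}(d)^{-3/4}d^{-\delta}\ll1 .
\end{equation}

There is also a density at infinity. Let $f_a$ be the polynomial displayed at
the start of this section, with $\mu=p$. Write $f_a(x)=x^gh_a(x+p/x)$. The
coefficients of the monic polynomial $h_a$ are obtained from $a$ by a
unitriangular affine substitution. If $\beta_1,\ldots,\beta_g$ are the roots of
$h_a$, put
$$D(a)=\prod_{i<j}(\beta_i-\beta_j)^2\prod_j(\beta_j^2-4p)\in\Z,
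\qquad V=p^{g(g+1)/2}.$$
Call $a$ a \emph{Weil vector} if all roots of $f_a$ have absolute value
$\sqrt p$. Weil vectors lie in the box
$$B=\Big\{a\in\Z^g\ :\ |a_i|\le\tbinom{2g}{i}p^{i/2}\Big\},
\qquad |B|\asymp V^{1/2}.$$

Let $\sigma$ be the probability density on $\R^g$ of the first $g$ coefficients
of the characteristic polynomial of a Haar random element of $USp(2g)$. Put
$\sigma_p(a)=V^{-1/2}\sigma(a_1p^{-1/2},\ldots,a_gp^{-g/2})$. By the Weyl
integration formula,
\begin{equation}\label{eqn:ST}
V\sigma_p(a)=(2\pi)^{-g}|D(a)|^{1/2}
\end{equation}
for Weil vectors, and $\sigma_p(a)=0$ otherwise. On its compact support, $\sigma$
is the square root of a polynomial that vanishes on the boundary. So $\sigma$ is
H\"older continuous of exponent $1/2$ on $\R^g$. If $F$ has period
$d\le\sqrt p$ and $|F|\le1$, then
\begin{equation}\label{eqn:riemann}
\begin{aligned}
\frac1{|B|}\sum_{a\in B}F(a)&=\E F+O(dp^{-1/2}),\\
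\sum_a\sigma_p(a)F(a)&=\E F+O(d^{1/2}p^{-1/4}).
\end{aligned}
\end{equation}

\section{A mass formula}

Let $w(a)$ be the number of isomorphism classes of principally polarized abelian
varieties $(A,\lambda)$ over $\F_p$ with Frobenius polynomial $f_a$, each counted
with weight $1/\#\op{Aut}(A,\lambda)$. The moduli space of such varieties has
geometrically irreducible fibers over $\Z$, of dimension $g(g+1)/2$ \cite{FC}.
The Lang--Weil estimate gives
\begin{equation}\label{eqn:total}
\sum_aw(a)=V\big(1+O(p^{-1/2})\big).
\end{equation}

Call a Weil vector $a$ \emph{good} if $p\nmid D(a)$ and the Galois group of $f_a$
is the full group $W$ of signed permutations of $g$ letters. Let $\calG$ be the
set of good vectors. For good $a$, the polynomial $f_a$ is ordinary, because
$\prod_j(\beta_j^2-4p)\equiv a_g^2\pmod p$. A root $\alpha$ generates a CM field
$K$, whose real subfield $K^+$ is generated by $\beta=\alpha+p/\alpha$. Let
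$\rho_a$ be the Galois representation induced from the quadratic character of
$K/K^+$. It is the standard representation of $W$, and so it is faithful and
irreducible. Its $L$-function $L(s)=\prod_\ell L_\ell(s)$ is entire.

\begin{thm}\label{thm:mass}
Let $a$ be good, and let $D=D(a)$. Then $\nu_\ell(a)=L_\ell(1)$ for
$\ell\nmid pD$, and
$$w(a)=V\sigma_p(a)\,L(1)\prod_{\ell\mid D}\frac{\nu_\ell(a)}{L_\ell(1)} .$$
\end{thm}

\begin{rem}
This is a form of the product formula of \cite{AAGG} in which all polarizations
are counted together. We give a proof because the exact constant will matter.
\end{rem}

\begin{proof}
Put $R=\Z[\alpha,p/\alpha]$. We use the description of ordinary varieties due to
Deligne and Howe \cite{Del,Ho}. The varieties counted by $w(a)$ correspond to
pairs $(I,\xi)$. Here $\xi\in K^\times$ is purely imaginary and positive for a
certain fixed CM type, and $I$ is a fractional ideal of $R$ that is self-dual for
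the form $\op{Tr}(\xi x\bar y)$. The isomorphisms are the maps
$(I,\xi)\mapsto(zI,\xi/z\bar z)$ with $z\in K^\times$.

Let $U$ be the $\Q$-torus of elements of $K$ of norm one over $K^+$. Let
$\chi_1,\ldots,\chi_g$ be its characters given by the CM type, and let $\alpha_j$
be the corresponding conjugates of $\alpha$. The Galois group acts by the same
sign on
$$\omega_0=\bigwedge_j\frac{d\chi_j}{\chi_j}\qquad\text{and}\qquad
\sqrt D=\prod_{i<j}(\beta_i-\beta_j)\prod_j(\alpha_j-\bar\alpha_j).$$
Hence $\omega_U=\omega_0/\sqrt D$ is defined over $\Q$. It gives $U(\R)$ the
volume $(2\pi)^g|D|^{-1/2}$. The Tamagawa number of $U$ is $2$ \cite{On}. So for
the measure $\prod_\ell L_\ell(1)|\omega_U|_\ell$ on the finite adelic points,
\begin{equation}\label{eqn:tam}
\op{vol}\big(U(\Q)\backslash U(\mathbb{A}_f)\big)=2L(1)(2\pi)^{-g}|D|^{1/2}.
\end{equation}

Let $\Xi_\ell$ be the finite set of purely imaginary invertible elements of
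$K_\ell=K\otimes\Q_\ell$, modulo norms $z\bar z$. For $\xi\in\Xi_\ell$, set
$$m_\ell(\xi)=\sum_I\op{vol}\big(\op{Stab}(I),|\omega_U|_\ell\big)^{-1},
\qquad M_\ell=\sum_{\xi\in\Xi_\ell}m_\ell(\xi).$$
The first sum runs over the $U(\Q_\ell)$-orbits of $R$-stable lattices
$I\subset K_\ell$ that are self-dual for $\xi$.

If $\ell\nmid D$, and in particular if $\ell=p$, then $R\otimes\Z_\ell$ is
\'etale over $\Z_\ell$. Exactly one class $\xi$ admits a self-dual lattice, and
these lattices form one orbit. The stabilizer is $U(\Z_\ell)$, of volume
$\ell^{-g}\#U(\F_\ell)$. Thus $M_\ell=L_\ell(1)$.

We show next that $M_\ell=\nu_\ell(a)$ for every $\ell\ne p$. Let $\omega_1$ be a
generator over $\Z$ of the invariant top forms on $G_1$. Translate it to the coset
$\{\mu=p\}$ by an element of $G(\Z_\ell)$. The fiber $Y=\op{ch}^{-1}(a,p)$ consists
of regular semisimple elements. It carries the Leray form
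$\omega_Y=\omega_1/(da_1\cdots da_g)$, and
$$\nu_\ell(a)=\op{vol}\big(Y(\Z_\ell),|\omega_Y|\big)\big/
\op{vol}\big(G_1(\Z_\ell),|\omega_1|\big).$$
A point $\gamma\in Y(\Q_\ell)$ makes $\Q_\ell^{2g}$ a free $K_\ell$-module of rank
one. In this way the orbits of $G_1(\Q_\ell)$ on $Y(\Q_\ell)$ correspond to the
elements of $\Xi_\ell$, and the stabilizers are $U(\Q_\ell)$. Diagonalizing
$\gamma$, we find
$$\det\big(1-\op{Ad}\gamma\mid\op{Lie}G_1/\op{Lie}U\big)=\pm D/V,
\qquad da_1\cdots da_g=\pm\sqrt D\,\omega_0,$$
the second identity being taken along $U\gamma$. The Weyl Jacobian formula gives
$\omega_Y=\pm V^{-1}\omega_1/\omega_U$, and $V$ is an $\ell$-adic unit. Since
$G_1(\Q_\ell)$ is transitive on self-dual lattices, the orbit belonging to $\xi$
contributes $m_\ell(\xi)$ to $\nu_\ell(a)$. This proves the identity.

It remains to pass from local to global classes. Fix a positive $\xi_0$, and
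define a sign on $\Xi_\ell$ by the Hilbert symbols of $K^+$:
$$\epsilon_\ell(\xi)=\prod_{v\mid\ell}(\xi/\xi_0,\beta^2-4p)_v .$$
By the Hasse norm theorem and reciprocity, the positive $\xi$ modulo norms
correspond to the families $(\xi_\ell)$ that equal $\xi_0$ for almost all $\ell$
and satisfy $\prod_\ell\epsilon_\ell(\xi_\ell)=1$. Each such class contributes to
$w(a)$ the volume (\ref{eqn:tam}) times $\prod_\ell m_\ell(\xi)/L_\ell(1)$. With
$M'_\ell=\sum_\xi\epsilon_\ell(\xi)m_\ell(\xi)$, we obtain
$$w(a)=L(1)(2\pi)^{-g}|D|^{1/2}
\Big(\prod_\ell\frac{M_\ell}{L_\ell(1)}+\prod_\ell\frac{M'_\ell}{L_\ell(1)}\Big).$$

The norm $n=\prod_j(\alpha_j-\bar\alpha_j)^2$ of $\beta^2-4p$ is not a rational
square, because the Galois group is $W$. So some prime $\ell$ ramifies in
$\Q(\sqrt n)$, and there is $u\in\Z_\ell^\times$ with $(u,n)_\ell=-1$. Replacing
$\xi$ by $u\xi$ preserves $m_\ell$ and changes the sign of $\epsilon_\ell$. Thus
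$M'_\ell=0$, and the theorem follows from (\ref{eqn:ST}).
\end{proof}

\section{An approximation in the mean}

\begin{thm}\label{thm:mean}
There is a constant $c>0$ such that, for $1\le Q\le p^c$,
$$\sum_{a\in\Z^g}\Big|\frac{w(a)}V-\sigma_p(a)\sum_{d\le Q}\Delta_d(a)\Big|
\ll Q^{-c}.$$
\end{thm}

The proof needs two lemmas. The first is a sieve argument of the kind used by
Chavdarov \cite{Ch}.

\begin{lemma}\label{lem:good}
The number of Weil vectors that are not good is $O(p^{-1/9}|B|)$.
\end{lemma}

\begin{proof}
As a polynomial in $a_g$, the discriminant $D(a)$ has degree $g+1$ and leading
coefficient $\pm g^g$. The coordinate $a_g$ ranges over at least $p$ consecutive
integers. So $p$ divides $D(a)$ for a proportion $O(1/p)$ of $B$.

A proper subgroup of $W$ misses some conjugacy class, that is, some signed cycle
type. Fix a type. For an odd prime $\ell\ne p$, let $J_\ell(a)$ be $1$ if
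$\ell\nmid D(a)$ and Frobenius acts with this type on the roots of $f_a$ modulo
$\ell$, and let it be $0$ otherwise. The type prescribes the degrees of the
irreducible factors of $h_a$ modulo $\ell$, and the quadratic character of
$\beta^2-4p$ at a root $\beta$ of each factor. In $\F_{\ell^m}$, each value
$\pm1$ of that character is taken $\ell^m/2+O(1)$ times. Hence $\E J_\ell\gg1$ for
large $\ell$.

Let $t$ be the number of primes up to $p^{1/8}$. By (\ref{eqn:riemann}), the sum
of $J_\ell-\E J_\ell$ over the odd primes in this range has mean square $O(t)$ on
$B$. So all the $J_\ell$ vanish on a proportion $O(1/t)$ of $B$. For every other
$a$, the Galois group meets the given class.
\end{proof}

Put $b_a(\ell)=\ell(\nu_\ell(a)-1)$ for $\ell\ne p$, and $b_a(p)=0$. By
Theorem~\ref{thm:local}, these numbers are bounded by an absolute constant once $g$
is fixed, \emph{even when $\ell$ divides $D(a)$}. For $a\in\calG$ and
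$\ell\nmid pD(a)$, Theorem~\ref{thm:mass} gives
\begin{equation}\label{eqn:trace}
b_a(\ell)=\op{trace}\rho_a(\op{Frob}_\ell)+O(1/\ell).
\end{equation}
For $k\ge1$, let $b_a^{[k]}$ be the multiplicative function whose value at
$\ell^e$ is $b_a(\ell)^e$ for $e\le k$ and $0$ for $e>k$. Write $b_a=b_a^{[1]}$. We
have $b_a^{[k]}(n)\ll_{k,\varepsilon}n^\varepsilon$.

\begin{lemma}\label{lem:sieve}
There is a constant $C_1$, depending only on $g$, such that for every $k$, every
$X\ge p^{C_1}$, and all complex numbers $u_n$,
$$\sum_{a\in\calG}\Big|\sum_{n\le X}u_nb_a^{[k]}(n)\Big|^2
\ll_{k,\varepsilon}X^{1+\varepsilon}\sum_{n\le X}|u_n|^2 .$$
\end{lemma}

\begin{proof}
By duality, it is enough to show that
$\sum_{a'\in\calG}|S(a,a')|\ll X^{1+\varepsilon}$ for each $a\in\calG$, where
$$S(a,a')=\sum_nb_a^{[k]}(n)\,b_{a'}^{[k]}(n)\,e^{-n/X}.$$

Only $O(1)$ good vectors $a'$ have the same splitting field as $a$. Indeed, a
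root of $f_{a'}$ generates one of the $O(1)$ ideals of that field that divide
$p$. Two such roots that generate the same ideal differ by a root of unity, and
the field has $O(1)$ roots of unity. For these $a'$ we use the trivial bound
$S(a,a')\ll X^{1+\varepsilon}$.

For all other $a'$, the self-dual irreducible representations $\rho_a$ and
$\rho_{a'}$ are not isomorphic, so their tensor product has no invariants. By
Mackey's formula, it is a sum of representations induced from nontrivial quadratic
characters of fields of degree at most $g^2$. These characters have conductors and
base fields of discriminant $p^{O(1)}$, since the degrees are bounded and only
primes dividing $pD(a)D(a')$ ramify. Hence $L(s,\rho_a\otimes\rho_{a'})$ is entire.
For $\op{Re}s\ge3/4$, the convexity bound makes it $O((p(1+|s|))^{C})$.

By (\ref{eqn:trace}), the Dirichlet series with coefficients
$b_a^{[k]}(n)b_{a'}^{[k]}(n)$ is this $L$-function times an Euler product. On
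$\op{Re}s\ge3/4$, its factors are $1+O_k(\ell^{-3/2})$, except at the
$O(\log p/\log\log p)$ primes dividing $pD(a)D(a')$, where they are $O_k(1)$. So
the product is holomorphic and $O_k(p)$ there. Mellin inversion and a shift to
$\op{Re}s=3/4$ give $S(a,a')\ll_kp^{C}X^{3/4}$, with $C$ independent of $k$. As
$|\calG|\le p^{O(1)}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mean}]
For $a\in\calG$, put
$$Z_a(s)=\sum_nb_a(n)n^{-s}=\prod_\ell\big(1+b_a(\ell)\ell^{-s}\big).$$
As in the last proof, $Z_a(s)$ is $L(s)$ times an Euler product that converges
absolutely for $\op{Re}s\ge3/4$, and $Z_a(s)\ll(p(1+|s|))^C$ in this half-plane.
Theorem~\ref{thm:mass} says that
\begin{equation}\label{eqn:wZ}
w(a)/V=\sigma_p(a)L_p(1)Z_a(1),\qquad L_p(1)=1+O(1/p).
\end{equation}
Let $X$ be a sufficiently large fixed power of $p$. A contour shift gives
$$Z_a(1)=\sum_{n\le X^2}\frac{b_a(n)}ne^{-n/X}+O(1/p).$$
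Let $\delta$ be as in (\ref{eqn:delta}). We may assume that $\delta\le1$. Put
$\eta=\delta/40$ and $T=p^{1/20}$, and assume that $Q\le p^\eta$. We shorten the
sum in three steps.

First, let $S_Y(a)$ be the part of the sum with $Y<n\le2Y$, where
$p^\eta\le Y\le X^2$. Fix $k\ge C_1/\eta$. Since $b_a$ is supported on squarefree
integers,
$$S_Y(a)^k=\sum_{n\le(2Y)^k}u_nb_a^{[k]}(n),$$
where $u_n\ll n^\varepsilon Y^{-k}$ is independent of $a$. For small
$\varepsilon$, Lemma~\ref{lem:sieve} gives
$\sum_{a\in\calG}|S_Y(a)|^{2k}\ll p^{1/2}$. Now $|B|\gg p^{3/2}$, so H\"older's
inequality gives $\sum_{a\in\calG}|S_Y(a)|\ll p^{-1/2k}|B|$. There are $O(\log p)$
dyadic ranges. In the remaining range $n\le p^\eta$, the factor $e^{-n/X}$ can be
dropped at a cost of $O(1/p)$.

Second, we have $b_a(n)/n=\sum_{\op{rad}(d)=n}\Delta_d(a)$. By
(\ref{eqn:delta}),
$$\sum_{\substack{\op{rad}(d)\le p^\eta\\ d>T}}|\Delta_d(a)|
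\le T^{-\delta/2}\sum_{n\le p^\eta}C^{\omega(n)}n^{-3/4}\ll p^{-\eta/2}.$$

Third, consider the sum of $\Delta_d$ over $Q<d\le T$ with
$\op{rad}(d)\le p^\eta$. By (\ref{eqn:orth}), (\ref{eqn:delta}), and
(\ref{eqn:riemann}), its mean square on $B$ is
$$\ll\sum_{d>Q}C^{\omega(d)}\op{rad}(d)^{-3/2}d^{-2\delta}+T^4p^{-1/2}
\ll Q^{-\delta}+p^{-3/10}.$$

Combine the three steps with (\ref{eqn:wZ}), (\ref{eqn:total}), and the bound
$\sigma_p\ll|B|^{-1}$. This proves the estimate of the theorem for the sum over
$a\in\calG$, if $c$ is small enough.

We still have to treat the vectors outside $\calG$. By Lemma~\ref{lem:good},
$$\sum_{a\notin\calG}\sigma_p(a)\Big|\sum_{d\le Q}\Delta_d(a)\Big|\ll Qp^{-1/9}.$$
By (\ref{eqn:riemann}), the sum of $\sigma_p(a)\sum_{d\le Q}\Delta_d(a)$ over all
$a$ is $1+O(Q^{3/2}p^{-1/4})$. Therefore
$\sum_{a\in\calG}w(a)/V=1+O(Q^{-c})$ for small $c$. Comparison with
(\ref{eqn:total}) gives $\sum_{a\notin\calG}w(a)/V\ll Q^{-c}$, and this completes
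the proof.
\end{proof}

\section{The Main Result}

Choose a principally polarized abelian variety $(A,\lambda)$ of dimension $g$ over
$\F_p$ at random, with probability proportional to $1/\#\op{Aut}(A,\lambda)$. If
its Frobenius polynomial is $f_a$, then its number of points is
$$N(a)=f_a(1)=1+p^g+\sum_{i=1}^gn_ia_i,$$
where $n_i=1+p^{g-i}$ for $i<g$, and $n_g=1$.

For $m$ prime to $p$ and $\calC\subset(\Z/m)^g$, consider the elements
$\gamma\in G(\Z/m)$ with multiplier $p$. Let $P_m(\calC)$ be the proportion of them
for which $a(\gamma)\in\calC$ and $\det(1-\gamma)$ is a unit. Write $P_m$ when
$\calC=(\Z/m)^g$. Let $\varphi$ be Euler's function, and put
$$\mathfrak{S}_p=\prod_{\ell\ne p}\frac{\ell P_\ell}{\ell-1}.$$

\begin{thm}\label{thm:main}
Let $g\ge2$. For every $\kappa>0$,
$$\op{Prob}\big(\#A(\F_p)\text{ is prime}\big)
=\frac{\mathfrak{S}_p}{g\log p}+O\big((\log p)^{-\kappa}\big).$$
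More generally, fix $m\ge1$ and $\calC\subset(\Z/m)^g$. The probability that
$\#A(\F_p)$ is prime and that $a\bmod m$ lies in $\calC$ is
$$\frac1{g\log p}\cdot\frac{mP_m(\calC)}{\varphi(m)}
\prod_{\ell\nmid mp}\frac{\ell P_\ell}{\ell-1}+O\big((\log p)^{-\kappa}\big).$$
\end{thm}

\begin{rem}
The proof shows that the factors of $\mathfrak{S}_p$ are $1+O(\ell^{-2})$. They are
nonzero, as one sees from block sums of $2\times2$ matrices with determinant $p$
and trace different from $1+p$. So $\mathfrak{S}_p$ lies between two positive
constants, and the theorem is an asymptotic formula.
\end{rem}

\begin{rem}
The orders $N(a)$ lie in an interval of length about $x^{1-1/2g}$ around $x=p^g$.
For $g=1$ this is too short for what is known about primes, and we obtain nothing
on the original conjecture of Galbraith and McKee. The constant in our error term
is ineffective, because the input on primes depends on Siegel's theorem.
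\end{rem}

\begin{proof}
Let $\vartheta(n)$ be $\log n$ if $n$ is prime and $0$ otherwise. Let
$\Lambda_d(n)$ be $d/\varphi(d)$ if $n$ is prime to $d$ and $0$ otherwise.

\begin{lemma}\label{lem:primes}
Fix $\kappa$ and $\kappa'$. If $F$ has period $d\le(\log p)^{\kappa'}$ and
$|F|\le1$, then
$$\sum_a\sigma_p(a)F(a)\,\vartheta(N(a))
=\E\big(F\cdot\Lambda_d(N)\big)+O\big((\log p)^{-\kappa}\big).$$
\end{lemma}

\begin{proof}
Cut each side of $B$ into about $(\log p)^{2\kappa+2}$ nearly equal intervals, and
cut each resulting box into residue classes modulo $d$. On each cell $P$ of this
partition, $F$ and $\Lambda_d(N)$ are constant, and $\sigma_p$ varies by
$O(|B|^{-1}(\log p)^{-\kappa-1})$. The number of cells is $(\log p)^{O(1)}$. In view
of (\ref{eqn:riemann}), it is enough to prove that, for each cell and every
$\kappa_1$,
\begin{equation}\label{eqn:cellsum}
\sum_{a\in P}\big(\vartheta-\Lambda_d\big)(N(a))\ll|B|(\log p)^{-\kappa_1}.
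\end{equation}

The values of $N$ on $B$ lie in an interval $(x,x+H]$, with $x\sim p^g$ and
$H\asymp p^{g-1/2}\gg x^{3/4}$. Let $\Pi$ be the product of the primes below
$\exp((\log x)^{1/10})$, and write $e(\theta)=e^{2\pi i\theta}$. For
$x^{5/8+\varepsilon}\le H\le x^{1-\varepsilon}$ and every $\kappa_2$, we have
\begin{equation}\label{eqn:short}
\sup_{\theta\in\R}\Big|\sum_{x<n\le x+H}(\vartheta-\Lambda_\Pi)(n)\,e(n\theta)\Big|
\ll H(\log x)^{-\kappa_2}.
\end{equation}
This is the linear case of \cite[Theorem~1.1(ii)]{MSTT}, and it goes back to Zhan
\cite{Z}. It is stated there for the von Mangoldt function, but the higher prime
powers contribute only $O(x^{1/2}\log x)$.

Let $\Psi(\theta)=\sum_{a\in P}e(N(a)\theta)$. We claim that
\begin{equation}\label{eqn:L1}
\int_0^1|\Psi(\theta)|\,d\theta\ll(\log p)^g|B|/H .
\end{equation}
Put $s_i=p^{i/2}$, and let $\|\cdot\|$ denote the distance to the nearest integer.
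The cell is a product of progressions with difference $d$, so
$|\Psi(\theta)|\ll\prod_i\min(s_i,\|dn_i\theta\|^{-1})$. The map
$\theta\mapsto d\theta$ preserves the measure on $\R/\Z$, so we may take $d=1$ in
this bound.

Let $1\le R_i\le s_i$ be powers of two. We show by descending induction on $i$ that
$$\{\theta\in\R/\Z\ :\ \|n_j\theta\|\le R_j/s_j\text{ for all }j\ge i\}$$
is covered by $O(R_i\cdots R_g)$ intervals of length $1/(n_is_i)$. This is clear
for $i=g$. For $i\ge2$, multiplication by $n_{i-1}$ takes one of these intervals to
an interval of length $O(p^{1-i/2})=O(1)$. The condition for $j=i-1$ therefore cuts
out a subset that is covered by $O(R_{i-1})$ intervals of length
$1/(n_{i-1}s_{i-1})$. This completes the induction. For $i=1$, the set has measure
$O(R_1\cdots R_g/H)$, since $n_1s_1\asymp H$. Multiply by $\prod_is_i/R_i$ and sum
over the $O((\log p)^g)$ choices of the $R_i$ to get (\ref{eqn:L1}).

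By Fourier inversion, (\ref{eqn:short}) and (\ref{eqn:L1}) prove
(\ref{eqn:cellsum}) with $\Lambda_\Pi$ in place of $\Lambda_d$. Finally, fix
$a_1,\ldots,a_{g-1}$ and let $a_g$ vary in the cell. Then $N(a)$ runs through a
progression with difference $d$ and more than $p^{1/2}$ terms. Every prime factor of
$d$ divides $\Pi$. By the fundamental lemma of the sieve \cite[ch.~6]{IK}, applied
with level $p^{1/4}$, the average of $\Lambda_\Pi$ on this progression is
$\Lambda_d(N)+O((\log p)^{-\kappa_1})$. This proves (\ref{eqn:cellsum}).
\end{proof}

We return to the theorem. Let $1_\calC$ be the indicator function of $\calC$, viewed
as a function on $\Z^g$. Apply Theorem~\ref{thm:mean} with
$Q=(\log p)^{(\kappa+1)/c}$, where we may assume that $c\le1/2$. Use the bound
$\vartheta(N(a))\ll\log p$ for the error, and apply Lemma~\ref{lem:primes} to each
function $1_\calC\Delta_d$, with period $dm$ and with a larger exponent. We obtain
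$$\frac1V\sum_aw(a)1_\calC(a)\vartheta(N(a))
=\sum_{d\le Q}\E\big(1_\calC\,\Delta_d\,\Lambda_{dm}(N)\big)
+O\big((\log p)^{-\kappa}\big).$$

Write $d=d_1d_2$, where all prime factors of $d_1$ divide $m$, and $d_2$ is prime to
$m$. By the Chinese remainder theorem, the mean is the product of
$$\E\big(1_\calC\,\Delta_{d_1}\Lambda_m(N)\big)\qquad\text{and}\qquad
\E\big(\Delta_{d_2}\Lambda_{d_2}(N)\big).$$
Recall that $\Delta_{\ell^k}$ is orthogonal to functions of period $\ell^{k-1}$. So
the first factor vanishes unless $d_1\mid m$. Since
$\sum_{d_1\mid m}\Delta_{d_1}=\prod_{\ell^k\| m}\nu_{\ell,k}$, its sum over $d_1$ is
$mP_m(\calC)/\varphi(m)$.

The second factor is multiplicative, and it vanishes unless $d_2$ is squarefree and
prime to $p$. The value $N(a)$ is uniformly distributed modulo $\ell$, because
$n_g=1$. Hence, for $\ell\ne p$,
$$\frac{\ell P_\ell}{\ell-1}-1=\E\big(\Delta_\ell\Lambda_\ell(N)\big)
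=\E\big(\Delta_\ell\cdot(\Lambda_\ell(N)-1)\big)\ll\ell^{-2}.$$
The last step uses $\Delta_\ell\ll1/\ell$ and $\E|\Lambda_\ell(N)-1|=2/\ell$. The sum
over $d$ can therefore be completed with an error $O(Q^{-1/2})$, and the completed
sum is the Euler product of the theorem.

To finish, note that $\log N(a)=g\log p+O(p^{-1/2})$ on $B$, and use
(\ref{eqn:total}).
\end{proof}

\section{Curves of Genus Two}

\begin{ex}
For $g=2$, the local proportions are computed in \cite{CFHS}:
$$1-P_\ell=
\begin{cases}
\dfrac{\ell^2-2}{(\ell^2-1)(\ell-1)}&\text{if }\ell\nmid p-1,\\[3mm]
\dfrac{\ell(\ell^4-\ell-1)}{(\ell^4-1)(\ell^2-1)}&\text{if }\ell\mid p-1.
\end{cases}$$
In particular, $P_2=19/45$, and the factor of $\mathfrak{S}_p$ at $2$ is $38/45$.
Apart from an immaterial factor at $\ell=p$, the product $\mathfrak{S}_p$ is the
constant $c_p$ of their conjecture.
\end{ex}

\begin{cor}\label{cor:two}
Let $J$ be the Jacobian of the curve $y^2=F(x)$ over $\F_p$, and let $\kappa>0$. If
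$F$ is a uniformly random squarefree polynomial of degree six, then
$$\op{Prob}\big(\#J(\F_p)\text{ is prime}\big)
=\frac{\mathfrak{S}_p}{2\log p}+O\big((\log p)^{-\kappa}\big).$$
If $F$ is a uniformly random monic squarefree polynomial of degree five, then the
same formula holds with $\frac9{19}\mathfrak{S}_p$ in place of $\mathfrak{S}_p$.
\end{cor}

\begin{rem}
The conjectures in \cite{CFHS} compare these probabilities with the density of primes
in the interval $[(\sqrt p-1)^4,(\sqrt p+1)^4]$. That density is asymptotic to
$1/(2\log p)$ by the prime number theorem in short intervals, so the corollary proves
them. In genus three and above, the Jacobians no longer account for almost all
principally polarized varieties over $\F_p$, and Theorem~\ref{thm:main} does not
decide the question for curves.
\end{rem}

\begin{proof}
A uniformly random squarefree binary sextic form gives each curve $\mathcal{X}$ of
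genus two with probability proportional to $1/\#\op{Aut}(\mathcal{X})$. All but a
proportion $O(1/p)$ of these forms have degree six in $x$. By the theorems of Torelli
and Weil, taking Jacobians identifies curves of genus two with geometrically
indecomposable principally polarized surfaces, and it preserves automorphism groups.
The decomposable surfaces form a divisor in the moduli space, so they have probability
$O(1/p)$. The first assertion now follows from Theorem~\ref{thm:main}.

There are $p^5-p^4$ monic squarefree quintics. They describe the curves with a marked
rational Weierstrass point, modulo a group of $p(p-1)$ substitutions. Hence a random
quintic gives $\mathcal{X}$ with probability
$$p^{-3}\,n(\mathcal{X})/\#\op{Aut}(\mathcal{X}),$$
where $n(\mathcal{X})$ is the number of rational Weierstrass points.

The nonzero points of $J[2]$ correspond to pairs of Weierstrass points, and this
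identifies $Sp_4(\F_2)$ with the symmetric group on six letters. If $\#J(\F_p)$ is odd,
then Frobenius fixes no pair, so its cycle type is $(6)$, $(3,3)$, or $(5,1)$. In the
first two cases, $n(\mathcal{X})=0$ and $f_a\equiv(x^2+x+1)^2\pmod2$. In the last case,
$n(\mathcal{X})=1$ and $f_a\equiv x^4+x^3+x^2+x+1\pmod2$.

We therefore apply Theorem~\ref{thm:main} with $m=2$ and $\calC=\{(1,1)\}$. One fifth
of the permutations of six letters are $5$-cycles, so $P_2(\calC)=1/5$. This replaces
the factor $38/45$ by $2/5$, and the ratio of these two numbers is $9/19$.
\end{proof}

\end{document}
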